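# Classification and exact embeddings of Weinstein handlebodies over the torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the Weinstein 4-manifolds obtained from $D^*T^2$ by attaching 2-handles along conormal lifts of closed geodesics. They include the complements of centered smoothings of toric divisors and the Milnor fibres of the singularities $T_{p,q,r}$. Two of them are symplectomorphic if and only if their slopes are mutation equivalent. One admits an exact embedding into another if and only if its slopes form part of a list mutation equivalent to the slopes of the other. We also prove that every closed exact Lagrangian in such a manifold is orientable and has Maslov class zero. As an application, one $T_{p,q,r}$ Milnor fibre embeds in another if and only if the singularities are adjacent.

## 1. Introduction

Handlebody diagrams are a good way to show that two Weinstein manifolds agree, or that one contains another. It is much harder to show that the coincidences one can draw are the only ones. This article proves that they are, for handlebodies built on the cotangent bundle of the torus. The argument has two parts. We first show that an exact embedding between two such manifolds automatically respects gradings. We then show that it forces an open embedding of the mirror algebraic surfaces, which can be read off from the attaching curves.

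We begin with the manifolds. Acu, Capovilla-Searle, Gadbled, Marinković, Murphy, Starkston and Wu [ACG] considered a toric divisor smoothed at a set of vertices for which the Delzant polygon is centered. They proved that its complement is $D^*T^2$ with one 2-handle for each smoothed vertex, attached along the conormal lift of a geodesic. They also found lists of slopes, unrelated by $SL(2,\mathbb Z)$, that give the same Weinstein manifold, and they expected mutations to produce more.

The same handlebodies, with arbitrary slopes, appear in the work of Shende, Treumann and Williams [STW]. Hacking and Keating [HK1] proved that they are the mirrors of log Calabi–Yau surfaces with maximal boundary. They are also the total spaces of exact almost toric fibrations, and the class contains the Milnor fibres of the simple elliptic and hypersurface cusp singularities.

**Definition 1.1.** A *seed* is a finite unordered list $c=\{v_1,\dots,v_k\}$ of primitive vectors in $\mathbb Z^2$, with repetitions allowed. Choose distinct closed geodesics in $T^2$ with conormal vectors $v_i$. The Weinstein domain $W_c$ is obtained from $D^*T^2$ by attaching 2-handles along their co-oriented conormal lifts. We write $\widehat W_c$ for its completion.

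The *mutation* of $c$ at $v_j$ is given by
$$v_j\mapsto -v_j,\qquad v_i\mapsto v_i+\max(0,\,v_i\wedge v_j)\,v_j\quad(i\ne j).$$
We write $c\sim c'$ if the two seeds are related by mutations and $GL(2,\mathbb Z)$. We write $c\preceq c'$ if $c$ is a sublist of some $c''\sim c'$.

The slopes of [ACG] differ from the $v_i$ by a quarter turn, which affects neither relation. A seed also determines a smooth quasi-projective surface $U_c$, the mirror of $W_c$, recalled in Section 2. Our first result says that mutation accounts for every coincidence among the $W_c$.

**Theorem 5.4.** *For two seeds $c$ and $c'$ the following are equivalent.*

1. *$c\sim c'$.*
2. *$W_c$ and $W_{c'}$ are Weinstein deformation equivalent.*
3. *$\widehat W_c$ and $\widehat W_{c'}$ are symplectomorphic.*
4. *Their $\mathbb Z$-graded wrapped Fukaya categories over $\mathbb C$ are Morita equivalent.*
5. *$U_c\cong U_{c'}$.*

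In particular, this determines when two of the divisor complements in [ACG] are symplectomorphic. It also shows that Weinstein Kirby calculus can always exhibit the equivalence. We obtain it by solving the embedding problem.

**Theorem 5.3.** *For two seeds $c$ and $c'$ the following are equivalent.*

1. *There is an exact symplectic embedding $W_c\hookrightarrow\widehat W_{c'}$.*
2. *Up to Weinstein deformation, $W_{c'}$ is obtained from $W_c$ by attaching 2-handles.*
3. *$U_c$ is isomorphic to an open subset of $U_{c'}$.*
4. *$c\preceq c'$.*

In (1), the complement of the image is not assumed to be Weinstein, and nothing is assumed about gradings. Gradings are controlled by the next theorem, an analogue of the theorem of Kragh and Abouzaid [Kr] on cotangent bundles.

**Theorem 3.1.** *Every closed exact Lagrangian in $\widehat W_c$ is orientable and has Maslov class zero.*

Applied to the empty seed, our method shows that every exact torus in $\widehat W_c$ determines a cluster chart of $U_c$, and that any two exact tori intersect (Corollary 5.5).

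Finally, let $M_{p,q,r}$ be the Milnor fibre of $T_{p,q,r}: x^p+y^q+z^r+axyz$, where $p\le q\le r$ and $\frac1p+\frac1q+\frac1r\le1$. Keating [Ke1] showed that an adjacency of singularities gives an exact embedding of Milnor fibres. For these singularities the converse holds.

**Theorem 6.2.** *$M_{p,q,r}$ embeds symplectically in $\widehat M_{p',q',r'}$ if and only if $T_{p',q',r'}$ is adjacent to $T_{p,q,r}$, that is, if and only if $p\le p'$, $q\le q'$ and $r\le r'$.*

That mutation preserves $W_c$ is known [STW, HK1], and the expectation that exact tori correspond to cluster charts appears in [STW]. What is new here is the passage from an arbitrary symplectic map back to the seeds. We use two substantial results from Floer theory. One is the mirror theorem of [HK1]; see [Pa, Va] for recent alternative approaches. The other is Sylvan's theorem on Viterbo restriction [Sy].

The use of local systems of infinite rank in Section 3 goes back to Abouzaid [Ab2]. Section 4 relies on Mukai's inequality and 2-form [Mu1, Mu2], and it is modelled on the study of Fourier–Mukai partners in [BM, Ka]. That step is easy when $U_{c'}$ is affine. In general, however, $U_{c'}$ can contain infinitely many $(-2)$-curves and elliptic fibrations, and an exact torus need not be mirror to a family of points.

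Our results concern the existence of equivalences and embeddings. We do not classify embeddings, or Lagrangians, up to Hamiltonian isotopy.

**Outline.** Section 2 recalls the mirror surfaces and the restriction functor. Section 3 proves Theorem 3.1. Section 4 shows that a family of point-like objects on $U_c$ is always parametrized by an open subset of $U_c$. Section 5 deduces the main theorems, and Section 6 treats examples.

## 2. Mirror surfaces and restriction functors

We work over $\mathbb C$. For a variety or graded algebra $X$, we write $D(X)$ for the unbounded derived category of quasi-coherent sheaves or modules, and $\operatorname{Perf}X$ for the perfect complexes.

### 2.1. The mirror of a seed

A *Looijenga pair* $(Y,D)$ is a smooth rational projective surface with a singular nodal anticanonical curve. It carries a 2-form $\Omega$, unique up to scale, with simple poles along $D$ and no zeros.

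A *corner blow-up* is the blow-up of a node of $D$, with the reduced total transform as new boundary. An *interior blow-up* is the blow-up of a smooth point of $D$, with the strict transform as new boundary. Along any divisor on any smooth birational model, $\Omega$ has at most a simple pole. The polar divisors are exactly the boundary components of iterated corner blow-ups.

A *toric model* presents an iterated corner blow-up of $(Y,D)$ as an iterated interior blow-up of a toric pair. Its *seed* lists, for each interior blow-up, the primitive generator of the ray whose divisor contains the centre.

Given $c$, choose a smooth projective toric surface whose fan contains the rays $v_i$. For each $v_i$, blow up the point $-1$ of the corresponding boundary divisor, or of its strict transform if $v_i$ is repeated. Call the result $(Y_c,D_c)$, and put $U_c=Y_c\setminus D_c$. This surface does not depend on the fan, and it contains the torus $T=(\mathbb C^*)^2$. We use two facts.

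* **(L1)** A line bundle on $Y_c$ with degree zero on every component of $D_c$ is trivial on $D_c$ [HK1, §2.2].
* **(L2)** Any two toric models of a Looijenga pair are related by corner blow-ups and elementary transformations [HK1, Proposition 3.27 and the appendix by Lutz]. An elementary transformation changes the seed by a mutation, and every mutation arises in this way [GHK].

Thus every toric model of $(Y_c,D_c)$ has a seed equivalent to $c$, and $c\sim c'$ implies $U_c\cong U_{c'}$.

The canonical bundle of $W_c$ has a trivialization for which the zero section $T^2$ has Maslov class zero. We use it to grade the wrapped Fukaya category $\mathcal W(W_c)$ and to define Maslov classes.

**Theorem 2.1** (Hacking–Keating [HK1, Theorems 1.1 and 1.2]). *There is an equivalence $\operatorname{Perf}\mathcal W(W_c)\simeq\operatorname{Perf}U_c$. If $c\sim c'$, then $W_c$ and $W_{c'}$ are Weinstein deformation equivalent.*

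### 2.2. Viterbo restriction

A functor of small dg categories is a *homological epimorphism* if the induced restriction functor between derived categories of modules is fully faithful.

**Theorem 2.2** (Sylvan [Sy, Theorem 1.8]). *An exact embedding $V\hookrightarrow\widehat W$, with $V$ and $W$ Weinstein domains of the same dimension, induces a homological epimorphism*
$$r:\operatorname{Perf}\mathcal W(W)\to\operatorname{Perf}\mathcal W(V).$$
*Here $V$ carries the grading restricted from $W$.*

Sylvan states this for Liouville subdomains, assuming that both manifolds satisfy stop removal. Weinstein manifolds do so [GPS]. An exactly embedded domain becomes a Liouville subdomain after we add the differential of a compactly supported function to the Liouville form.

## 3. Closed exact Lagrangians

The goal of this section is the following theorem.

**Theorem 3.1.** *Every closed exact Lagrangian in $\widehat W_c$ is orientable and has Maslov class zero.*

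A nonzero Maslov class will give a periodic complex on the mirror. Periodic complexes on a surface have the following property.

**Lemma 3.2.** *Let $U$ be a smooth quasi-projective surface and $P\in D(U)$. Let $y:P\to P[n]$ be an isomorphism, with $n\neq0$ even, and let $\Theta$ denote conjugation by $y$ on $\operatorname{Hom}(P,P[1])$. Then every morphism $P\to P[1]$ that vanishes on cohomology sheaves lies in the image of $1-\Theta$.*

*Proof.* Write $H^i$ for the cohomology sheaves of $P$. Quasi-coherent sheaves on $U$ have injective dimension at most 2, so $P$ has a Cartan–Eilenberg resolution with three rows. It gives a natural convergent spectral sequence
$$E_2^{p,q}=\prod_{i\in\mathbb Z}\operatorname{Ext}^p(H^i,H^{i+q})\ \Longrightarrow\ \operatorname{Hom}(P,P[p+q]),\qquad 0\le p\le2 .$$
The only differential goes from $p=0$ to $p=2$. Hence the space $F^1$ of morphisms $P\to P[1]$ vanishing on cohomology fits into an exact sequence
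$$\prod_i\operatorname{Ext}^2(H^i,H^{i-1})\to F^1\to\prod_i\operatorname{Ext}^1(H^i,H^i)\to0 .$$
On each product, $\Theta$ translates the index by $n$ through isomorphisms of the factors. The equation $(1-\Theta)\eta=\xi$ can therefore be solved in each product, by recursion in both directions. So $1-\Theta$ is surjective on both products, and hence on $F^1$. ∎

*Proof of Theorem 3.1.* Let $L$ be a connected closed exact Lagrangian, with Maslov class $\mu\in H^1(L;\mathbb Z)$. Since $\mu$ reduces to $w_1(L)$ modulo 2, it suffices to prove $\mu=0$. Suppose that $\mu\ne0$. Then $\pi=\pi_1(L)$ is infinite, so $L$ has a metric of nonpositive curvature.

**Step 1: modules over the fundamental group.** Give $D^*L$ the restricted grading. Its wrapped category is generated by a cotangent fibre [Ab1]. The wrapped complex $R$ of the fibre has one generator $e_g$ for each $g\in\pi$, of degree $\mu(g)$. The $A_\infty$ operations respect the grading by $\pi$, so for degree reasons only the product is nonzero. By [Ab1] it has the form $e_ge_h=\pm e_{gh}$. Theorems 2.1 and 2.2 give a functor $r:\operatorname{Perf}U_c\to\operatorname{Perf}R$ with a fully faithful right adjoint $\Phi:D(R)\to D(U_c)$.

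Choose a connected orientable finite cover $L^+\to L$ on which the sign cocycle is trivial. The corresponding subalgebra $R^+\subset R$ is the group algebra of $\pi_1(L^+)$, graded by $\mu$. It is a direct summand of $R$ as a bimodule. Let
$$\Psi:D(R^+)\to D(U_c)$$
be induction to $R$ followed by $\Phi$. The bimodule splitting gives a retraction
$$\operatorname{Hom}(\Psi A,\Psi B)\to\operatorname{Hom}(A,B),\tag{3.1}$$
natural in $A$ and $B$.

**Step 2: a periodic complex.** On $L^+$ write $\mu=n\mu_0$, with $\mu_0$ primitive and $n>0$ even. Let $\gamma$ be a simple closed curve dual to $\mu_0$, and choose $\alpha\in H^1(L^+;\mathbb Z)$ with $\alpha(\gamma)=1$. Let
$$M=\mathbb C[x^{\pm1},y^{\pm1}],\qquad \deg x=0,\quad\deg y=n,$$
be the $R^+$-module on which $g$ acts by $x^{\alpha(g)}y^{\mu_0(g)}$.

For every perfect complex $K$ on $U_c$, the space
$$\operatorname{Hom}^*(K,\Psi M)=\operatorname{Hom}^*_R(rK,\,M\otimes_{R^+}R)$$
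has countable dimension. Cover $U_c$ by finitely many affine sets $\{f\ne0\}$, where $f$ is a section of an ample line bundle $A$. The sections of $H^i(\Psi M)$ over such a set form the direct limit of the spaces $\operatorname{Hom}(A^{-k},\Psi M[i])$, so they too have countable dimension. Thus $x$ has only countably many eigenvalues on these spaces. We can therefore choose $a\in\mathbb C^*$ such that $x-a$ is injective on every $H^i(\Psi M)$.

Put $N=M/(x-a)$. Let $\beta:N\to M[1]\to N[1]$ be the connecting morphism followed by the quotient map. By the choice of $a$, the morphism $\Psi\beta$ vanishes on cohomology sheaves. Multiplication by $y$ is an isomorphism $N\to N[n]$. Lemma 3.2 and the retraction (3.1) now show that
$$\beta\in(1-\Theta)\operatorname{Hom}(N,N[1]).\tag{3.2}$$

**Step 3: the contradiction.** Let $\widetilde L\to L^+$ be the infinite cyclic cover defined by $\mu_0$. The module $N$ lies in even degrees. Its linear endomorphisms of degree zero form the space $\mathbb C^{\mathbb Z}$, on which $\pi_1(L^+)$ acts by translation through $\mu_0$. By Shapiro's lemma,
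$$\operatorname{Hom}(N,N[1])=H^1(L^+;\mathbb C^{\mathbb Z})=H^1(\widetilde L;\mathbb C),$$
and $\Theta$ is induced by a generator of the deck group.

The class $\beta$ is that of the extension $M/(x-a)^2$, so it is the pullback of $\pm a^{-1}\alpha$. It is therefore nonzero on a lift $\tilde\gamma$ of $\gamma$. On the other hand, $\tilde\gamma$ is homologous to its deck translate, because the two curves cobound a copy of $L^+$ cut along $\gamma$. So every class in the image of $1-\Theta$ vanishes on $\tilde\gamma$. This contradicts (3.2). ∎

## 4. Families of point-like objects

Fix a seed, and write $(Y,D)=(Y_c,D_c)$ and $U=U_c$. For perfect complexes with proper support in $U$, the form $\Omega$ gives Serre duality $\operatorname{Ext}^i(E,F)\cong\operatorname{Ext}^{2-i}(F,E)^*$. We abbreviate $e(E)=\dim\operatorname{Ext}^1(E,E)$.

**Definition 4.1.** Let $S$ be a smooth connected quasi-projective surface. A *family* over $S$ is a perfect complex $\mathcal E$ on $S\times U$ whose support is proper over $S$. We write $E_s$ for its derived fibre over $s$. It is a *point family* if

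* $\operatorname{Ext}^*(E_s,E_t)=0$ for $s\ne t$, and
* the Kodaira–Spencer map $T_sS\to\operatorname{Ext}^1(E_s,E_s)$ is an isomorphism for every $s$.

**Theorem 4.2.** *A point family over $S$ gives rise to an open embedding $\varphi:S\hookrightarrow U$.*

The objects $E_s$ may be long complexes. We will show that, away from a fixed curve, a general $E_s$ has just one cohomology sheaf, and that this sheaf singles out a point of $U$. Three preliminary results are needed.

### 4.1. Mukai's inequality

The next lemma is due to Mukai [Mu2] for sheaves; see [HMS] for complexes. We include the short proof.

**Lemma 4.3.** *Let $A\xrightarrow{i}E\xrightarrow{p}B$ be an exact triangle of perfect complexes with proper support, with $\operatorname{Hom}(A,B)=0$. Then $e(A)+e(B)\le e(E)$.*

*Proof.* Consider those $\varepsilon\in\operatorname{Ext}^1(E,E)$ for which there exist $\alpha\in\operatorname{Ext}^1(A,A)$ and $\beta\in\operatorname{Ext}^1(B,B)$ with $\varepsilon i=i\alpha$ and $p\varepsilon=\beta p$. Since $\operatorname{Hom}(A,B)=0$, the pair $(\alpha,\beta)$ is unique, and it depends linearly on $\varepsilon$. Every pair occurs, because the obstruction to completing it to a morphism of triangles lies in $\operatorname{Ext}^2(B,A)=\operatorname{Hom}(A,B)^*=0$. ∎

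For a closed curve $Z\subset U$, let $G^i_Z(E)$ be the quotient of $H^i(E)$ by its largest subsheaf supported on $Z$. This construction commutes with direct sums. Apply Lemma 4.3 to the truncation triangles of $E$, and then to the sequences defining the $G^i_Z(E)$. This gives
$$\sum_i e\big(G^i_Z(E)\big)\le e(E).\tag{4.1}$$
For a sheaf $G$ with proper support, Riemann–Roch and Serre duality give
$$e(G)=2\dim\operatorname{End}(G)+c_1(G)^2 .\tag{4.2}$$

### 4.2. Mukai's 2-form

A family $\mathcal F$ over a smooth base $S$ defines a regular 2-form $\omega_{\mathcal F}$ on $S$. It is the pullback, under the Kodaira–Spencer map, of the Serre pairing on $\operatorname{Ext}^1(F_s,F_s)$; see [Mu1] and [HL, Chapter 10]. This pairing is nondegenerate, so the form of a point family is nowhere zero.

Up to a universal factor, $\omega_{\mathcal F}$ is obtained from the $\Omega^2_S$-component of the Atiyah–Chern character $\operatorname{ch}_2(\mathcal F)$, taken with supports [BF], by multiplying by $\Omega$ and integrating over $U$. In particular, $\omega_{\mathcal F}$ is additive in exact triangles and compatible with base change. If $\mathcal F$ is the structure sheaf of the graph of $\varphi:S\to U$, then $\omega_{\mathcal F}=\varphi^*\Omega$, after fixing the normalization.

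**Lemma 4.4.** *If a family $\mathcal F$ is supported on $S\times Z$ for a curve $Z$, then $\omega_{\mathcal F}=0$.*

*Proof.* By additivity we may assume $\mathcal F=\mathcal O_V$ for a subvariety $V\subset S\times Z$. We may also assume that $V$ dominates $S$. If $V=S\times C$ for a component $C$ of $Z$, then the family is constant. Otherwise $V$ is generically finite over $S$. Over an étale cover of a dense open subset of $S$, it is then a disjoint union of graphs of maps to $Z$. Such maps pull $\Omega$ back to zero. ∎

### 4.3. Elliptic fibrations

**Lemma 4.5.** *Let $f:Y\to\mathbb P^1$ be a morphism with connected fibres whose general fibre $F$ lies in $U$. Then $F$ has genus one and $f$ has a section.*

*Proof.* We have $K_Y\cdot F=0$, so $F$ has genus one, and every component of $D$ lies in a fibre. Let $\pi:Y\to\overline Y$ be the relatively minimal model. By the canonical bundle formula, $K_{\overline Y}$ is numerically a rational multiple of $F$. Hence $\pi^*K_{\overline Y}$ has degree zero on each component of $D$, and it is trivial on $D$ by (L1).

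Put $R=K_Y-\pi^*K_{\overline Y}$. We obtain an exact sequence
$$0\to\mathcal O_Y(R)\to\mathcal O_Y(-\pi^*K_{\overline Y})\to\mathcal O_D\to0 .$$
Since $H^*(Y,\mathcal O(R))=H^*(\overline Y,\mathcal O)=\mathbb C$, this gives $h^0(-K_{\overline Y})=2$. The members of this pencil are vertical, so $-K_{\overline Y}\sim F+B$ with $B$ effective and vertical.

The rational surface $\overline Y$ has $K^2=0$, so it contains a $(-1)$-curve $C$. By relative minimality, $C$ is horizontal. Then $1=F\cdot C+B\cdot C$ forces $F\cdot C=1$, so $C$ is a section. ∎

### 4.4. Proof of Theorem 4.2

In Steps 1–3 we freely replace $S$ by a dense open subset. In Step 4 we return to all of $S$.

**Step 1: the moving part.** Let $\mathcal H^i$ be the cohomology sheaves of $\mathcal E$. They have finitely many associated subvarieties. Choose a curve $Z\subset U$ containing the image of each one that does not dominate $U$. Let $\mathcal G^i$ be the quotient of $\mathcal H^i$ by its largest subsheaf supported on $S\times Z$. A local equation of $Z$ acts injectively on $\mathcal G^i$, and by generic flatness it also acts injectively on a general fibre. So for general $s$,
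$$H^i(E_s)=\mathcal H^i_s,\qquad G^i_Z(E_s)=\mathcal G^i_s .$$

Every component of $\operatorname{Supp}\mathcal G^i$ dominates $U$. For general $s$, each irreducible curve in $\operatorname{Supp}\mathcal G^i_s$ therefore moves in a covering family, and is nef. By (4.2), each nonzero $\mathcal G^i_s$ has $e\geq2$. Since $e(E_s)=2$, inequality (4.1) allows at most one nonzero $\mathcal G^i_s$. There is at least one, for otherwise Lemma 4.4 would give $\omega_{\mathcal E}=0$.

After a shift we may suppose that it is $G_s=\mathcal G^0_s$. Write $\mathcal G=\mathcal G^0$. By (4.2) and Lemma 4.4,
$$e(G_s)=2,\qquad\operatorname{End}(G_s)=\mathbb C,\qquad c_1(G_s)^2=0,\qquad\omega_{\mathcal E}=\omega_{\mathcal G}.$$
Moreover, $G_s$ is pure. Otherwise Lemma 4.3, applied to its largest zero-dimensional subsheaf, would give $e(G_s)\ge4$.

**Step 2: a rational map with $\varphi^*\Omega=\omega_{\mathcal E}$.** There are two cases.

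*Case 1: $G_s$ is zero-dimensional.* As $\operatorname{End}(G_s)=\mathbb C$, it is the structure sheaf of a point $\varphi(s)$. Generically, $\mathcal G$ is the structure sheaf of the graph of a rational map $\varphi$, and $\omega_{\mathcal G}=\varphi^*\Omega$.

*Case 2: $G_s$ is one-dimensional.* Its support is a connected union of nef curves, and $c_1(G_s)^2=0$. So the support is a single irreducible curve $F_s$ of square zero.

For general $s$ and $t$, the divisors $c_1(G_s)$ and $c_1(G_t)$ are disjoint. They are linearly equivalent because $Y$ is rational. The Stein factorization of the pencil they span is a morphism $f:Y\to\mathbb P^1$. A general $F_s$ is a smooth fibre $f^{-1}(b(s))$, where $b$ is a rational function on $S$. By Lemma 4.5, $f$ is an elliptic fibration with a section $o$.

The function $f-b(s)$ acts nilpotently on $G_s$, hence as zero. Thus $G_s$ is a simple vector bundle on $F_s$, of some rank $m$ and degree $d$ independent of $s$. By Atiyah's classification [At], $m$ and $d$ are coprime, and $G_s$ is determined by its determinant. Define $\varphi(s)\in F_s$ by
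$$\det G_s\cong\mathcal O_{F_s}\big(\varphi(s)+(d-1)\,o\big).$$

Let $\mathcal C=S\times_{\mathbb P^1}Y$. On the generic fibre of $\mathcal C\to S$, a class in $K_0$ is determined by its rank and determinant. So over a dense open subset of $S$,
$$[\mathcal G]=m[\mathcal O_{\mathcal C}]+[\mathcal O_{\Gamma_\varphi}]+(d-1)[\mathcal O_{\Gamma_{o\circ b}}],$$
where $\Gamma$ denotes a graph. The first and third families are pulled back from a curve, so their 2-forms vanish. Again $\omega_{\mathcal G}=\varphi^*\Omega$.

In both cases, $\varphi(s)$ lies in $\operatorname{Supp}E_s$ and determines $G_s$ up to isomorphism.

**Step 3: $\varphi$ is birational.** Suppose that $s\ne t$ lie in the open set on which the preceding statements hold, and that $\varphi(s)=\varphi(t)$. Then $G_s\cong G_t$. Since $\operatorname{Ext}^*(E_s,E_t)=0$, inequality (4.1) gives
$$8=e(G_s\oplus G_t)\le e(E_s\oplus E_t)=4,$$
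which is absurd. So $\varphi$ is generically injective, and hence birational.

**Step 4: $\varphi$ is an open embedding of all of $S$.** The support of $\mathcal E$ is proper over $S$, so it is closed in $S\times Y$. It therefore contains the closure of the graph of $\varphi$. Resolve $\varphi:S\dashrightarrow Y$ by a sequence of point blow-ups $\rho:\widetilde S\to S$. The resulting birational morphism $\tilde\varphi$ takes values in $U$, and
$$\tilde\varphi^*\Omega=\rho^*\omega_{\mathcal E}.$$

The right side vanishes along every exceptional curve of $\rho$. A birational morphism of smooth surfaces is a local isomorphism at the generic point of any curve that it does not contract. As $\Omega$ is nowhere zero, $\tilde\varphi$ must contract all the exceptional curves. So it descends to a morphism $\varphi:S\to U$.

Now $\varphi^*\Omega=\omega_{\mathcal E}$ is nowhere zero, so $\varphi$ is étale. An étale birational morphism of varieties is an open embedding. ∎

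## 5. Embeddings and equivalences

We first translate Theorem 4.2 into a statement about functors, and then into one about seeds.

**Proposition 5.1.** *A homological epimorphism $r:\operatorname{Perf}U_{c'}\to\operatorname{Perf}U_c$ gives a point family on $U_{c'}$ parametrized by $U_c$. Hence $U_c$ is isomorphic to an open subset of $U_{c'}$.*

*Proof.* Put $S=U_c$. By [BNP, §3], an exact dg functor $\operatorname{Perf}U_{c'}\to\operatorname{Perf}S$ is the integral transform with a bounded coherent kernel $\mathcal K$ whose support is proper over $S$. The kernel is perfect because $S\times U_{c'}$ is smooth.

By Grothendieck duality, the right adjoint $\Phi:D(S)\to D(U_{c'})$ has kernel $\mathcal E=\mathcal K^\vee[2]$. Thus $E_s=\Phi(\mathcal O_s)$. The Kodaira–Spencer map is the map induced by $\Phi$ on $\operatorname{Ext}^1(\mathcal O_s,\mathcal O_s)=T_sS$ [Br, Lemma 4.4]. Since $\Phi$ is fully faithful, $\mathcal E$ is a point family. ∎

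**Lemma 5.2.** *An open embedding $U_c\subset U_{c'}$ determines iterated corner blow-ups $\widetilde Y\to Y_c$ and $\widetilde Y'\to Y_{c'}$, and a morphism $\widetilde Y'\to\widetilde Y$ that is a sequence of interior blow-ups. In particular, $c\preceq c'$.*

*Proof.* The form $\Omega'$ of $Y_{c'}$ is nowhere zero on the torus $T\subset U_c$. So on $T$ it is a constant multiple of $z^m\,d\log z_1\wedge d\log z_2$, for some character $m$. Along the toric divisor with ray $v$, this form has a pole of order $1-\langle m,v\rangle$. All its poles are simple, so $m=0$. Thus $\Omega'$ is a multiple of the form $\Omega$ of $Y_c$.

The components of $D_c$ are therefore polar divisors of $\Omega'$, and they all appear on some iterated corner blow-up $\widetilde Y'$ of $Y_{c'}$. The birational map $Y_c\dashrightarrow\widetilde Y'$ contracts no curve. Its inverse is consequently a morphism, and so a composition of point blow-ups.

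Since $\Omega$ has no zeros on $\widetilde Y'$, each centre lies on the boundary. So each blow-up is a corner blow-up or an interior one. Interior blow-ups do not affect the nodes, so we may perform all the corner blow-ups first. This gives $\widetilde Y'\to\widetilde Y\to Y_c$.

The surface $\widetilde Y$ is the surface of Section 2.1 for the seed $c$ and a finer fan. Composing with its map to the toric surface gives a toric model of $(Y_{c'},D_{c'})$ whose seed contains $c$. By (L2), that seed is equivalent to $c'$. ∎

**Theorem 5.3.** *For two seeds $c$ and $c'$ the following are equivalent.*

1. *There is an exact symplectic embedding $W_c\hookrightarrow\widehat W_{c'}$.*
2. *Up to Weinstein deformation, $W_{c'}$ is obtained from $W_c$ by attaching 2-handles.*
3. *$U_c$ is isomorphic to an open subset of $U_{c'}$.*
4. *$c\preceq c'$.*

*Proof.* Assume (1). The restricted grading of $W_c$ differs from the standard one by a class in $H^1(W_c;\mathbb Z)$. On the zero section, this class is the Maslov class of an exact torus in $\widehat W_{c'}$, so it vanishes there by Theorem 3.1. The map $H^1(W_c;\mathbb Z)\to H^1(T^2;\mathbb Z)$ is injective, so the two gradings agree.

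Theorems 2.1 and 2.2 now give a homological epimorphism $\operatorname{Perf}U_{c'}\to\operatorname{Perf}U_c$, and Proposition 5.1 gives (3).

Lemma 5.2 shows that (3) implies (4). If $c\subset c''\sim c'$, then $W_{c''}$ is obtained from $W_c$ by attaching 2-handles, so (4) implies (2) by Theorem 2.1. Finally, deformation equivalent Weinstein domains have exact symplectomorphic completions [CE, Proposition 11.8], so (2) implies (1). ∎

**Theorem 5.4.** *For two seeds $c$ and $c'$ the following are equivalent.*

1. *$c\sim c'$.*
2. *$W_c$ and $W_{c'}$ are Weinstein deformation equivalent.*
3. *$\widehat W_c$ and $\widehat W_{c'}$ are symplectomorphic.*
4. *Their $\mathbb Z$-graded wrapped Fukaya categories over $\mathbb C$ are Morita equivalent.*
5. *$U_c\cong U_{c'}$.*

*Proof.* The implications (1)⇒(2)⇒(3) and (1)⇒(5)⇒(4) follow from Section 2.

A symplectomorphism of finite type Liouville manifolds can be deformed to an exact one [CE, Lemma 11.2]. So by Theorem 5.3, statement (3) gives $c\preceq c'$ and $c'\preceq c$. Statement (4) gives the same two relations, by Proposition 5.1 and Lemma 5.2.

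Mutation preserves the number of vectors in a seed. The two relations therefore force $c$ and $c'$ to have the same length, and then $c\preceq c'$ means $c\sim c'$. ∎

**Corollary 5.5.** *An exact Lagrangian torus $L\subset\widehat W_c$ gives rise to an open embedding $H^1(L;\mathbb C^*)\hookrightarrow U_c$. Its image is obtained from $T$ by elementary transformations. Any two exact Lagrangian tori in $\widehat W_c$ intersect.*

*Proof.* A Weinstein neighbourhood of $L$ is an exactly embedded copy of $W_\emptyset$, and $U_\emptyset=H^1(L;\mathbb C^*)$. The proof of Theorem 5.3 gives the open embedding. Its image is the torus of a toric model by Lemma 5.2, so (L2) applies.

Suppose that two exact tori are disjoint. Applying Theorem 2.2 to the union of their neighbourhoods gives two point families with $\operatorname{Ext}^*(E_s,E'_t)=0$ for all $s$ and $t$. Run Section 4.4 for both families with a common curve $Z$. If they lead to the same elliptic fibration, use a common section.

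Choose general $s$ and $t$ with $\varphi(s)=\varphi'(t)=p$. Inequality (4.1) for $E_s\oplus E'_t$ gives $e(G_s\oplus G'_t)\le4$, so $\operatorname{Ext}^1(G_s,G'_t)=0$. We show that this is impossible in each case.

* If one of the sheaves is $\mathcal O_p$, then the other maps onto it and $\chi(G_s,G'_t)=0$. So $\operatorname{Ext}^1\ne0$.
* If they are bundles on different curves through $p$, then $\chi(G_s,G'_t)=-c_1(G_s)\cdot c_1(G'_t)<0$. So $\operatorname{Ext}^1\ne0$.
* If they are bundles on the same fibre $F$, then $\operatorname{Ext}^1(G_s,G'_t)$ is an extension of $\operatorname{Hom}_F(G_s,G'_t)$ by $\operatorname{Ext}^1_F(G_s,G'_t)$. When the slopes differ, one of these is nonzero by Riemann–Roch. When the slopes agree, the ranks, degrees and determinants agree too. Then $G_s\cong G'_t$, and both are nonzero. ∎

## 6. Examples

### 6.1. Two handles

Up to $GL(2,\mathbb Z)$, a seed of two independent vectors has the form $c_{n,q}=\{(1,0),(q,n)\}$, with $n\ge1$ and $q$ a unit modulo $n$. The manifold $W_{c_{n,q}}$ has $\pi_1=\mathbb Z/n$ and $H_2=\mathbb Z$, whatever the value of $q$. Its symplectic classification is the same as the smooth classification of lens spaces.

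**Proposition 6.1.** *The completions of $W_{c_{n,q}}$ and $W_{c_{n',q'}}$ are symplectomorphic if and only if $n=n'$ and $q'\equiv\pm q^{\pm1}\pmod n$.*

*Proof.* An ordered pair $(v,w)$ is determined up to $GL(2,\mathbb Z)$ by $n=|v\wedge w|$ and by the residue $q$ with $w\equiv qv\pmod{n\mathbb Z^2}$. Exchanging the two vectors inverts $q$. Up to a shear, mutation at $v$ gives $(-v,w)$, which negates $q$. Now apply Theorem 5.4. ∎

For $n=4$ there is a single class. This recovers the equivalence between the slopes $\{(1,-1),(3,1)\}$ and $\{(0,1),(4,1)\}$, which was found by Kirby calculus in [ACG, §10.4].

### 6.2. Simple elliptic and cusp singularities

One singularity type is *adjacent* to another if it has arbitrarily small deformations with a singular point of the second type. We keep the conventions $p\le q\le r$ and $\frac1p+\frac1q+\frac1r\le1$. The Milnor fibres are simply connected, so every symplectic embedding between them is exact and respects gradings.

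**Theorem 6.2.** *$M_{p,q,r}$ embeds symplectically in $\widehat M_{p',q',r'}$ if and only if $T_{p',q',r'}$ is adjacent to $T_{p,q,r}$, that is, if and only if $p\le p'$, $q\le q'$ and $r\le r'$.*

*Proof.* If the inequalities hold, then adding $t(x^p+y^q+z^r)$ to $T_{p',q',r'}$ gives an adjacency. An adjacency gives an embedding by [Ke1, Lemma 9.9]. It remains to show that an embedding forces the inequalities.

By [Ke2], the mirror of $M_{p,q,r}$ is $U_c$, where $c$ consists of $p$, $q$ and $r$ copies of the three rays of $\mathbb P^2$. Its boundary $D$ is a triangle with self-intersections $(1-p,1-q,1-r)$. This cycle is negative semidefinite, a property preserved by corner blow-ups and their inverses. Define $c'$ and $D'$ in the same way.

By Theorem 2.2 and Proposition 5.1, an embedding gives $U_c\subset U_{c'}$. Lemma 5.2 then gives iterated corner blow-ups $\widetilde D$ of $D$ and $\widetilde D'$ of $D'$. Their components correspond, and $\widetilde D_i^2\ge(\widetilde D'_i)^2$ for every $i$.

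Every component of $\widetilde D$ has negative square, by semidefiniteness. So a $(-1)$-component of $\widetilde D'$ corresponds to a $(-1)$-component of $\widetilde D$, and contracting both preserves the inequalities. Undo the corner blow-ups of $D'$ in this way. We arrive at a triangle $D''$, obtained by contracting $\widetilde D$, with $(D''_i)^2\ge(D'_i)^2$.

We claim that $D''$ and $D$ have the same self-intersections up to order. In a negative semidefinite cycle, any two $(-1)$-components are disjoint. Indeed, if they met, their sum would either have positive square, or have square zero and meet a third component positively. Contractions therefore commute, so $\widetilde D$ has a unique minimal cycle.

This minimal cycle has length at most three. Up to symmetry, there is only one way to blow it up to a triangle, which proves the claim. Hence $p\le p'$, $q\le q'$ and $r\le r'$. ∎

For example, neither $M_{3,3,3}$ nor $M_{2,4,4}$ embeds in $\widehat M_{2,3,r}$ for any $r$, although the Milnor number of the target grows without bound.
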